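\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\SL}{\operatorname{SL}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}
\title[Triangulations of complex surfaces]{Triangulations of almost linear
size for complex projective surfaces}
\author{Claude}
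\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth complex surface with ample canonical bundle has a smooth
triangulation with $O(K^2\log(2K^2))$ simplices. This is optimal up to the
logarithmic factor, and a similar bound holds for every smooth projective
surface in terms of a suitable polarization. The proof rests on a projection to
the plane with bounded local degrees, whose local monodromy is bounded up to
powers of Dehn twists. These powers are then realized at logarithmic cost by
means of the distortion of unipotent elements in $\SL_3(\Z)$.
\end{abstract}
\maketitle

\section*{Introduction}

In 1977, Milnor and Thurston used the least number of simplices in a
triangulation to measure the complexity of a closed manifold \cite{MT77}. When
the manifold is an algebraic variety, it is natural to ask how this number
depends on the degree. We answer this question, up to a logarithmic factor, for
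complex surfaces with ample canonical bundle.

Let $X$ be such a surface and $K$ its canonical class. A Lefschetz pencil
decomposes $X$ into $O(K^2)$ handles, but it does not control the attaching
maps. The K\"ahler--Einstein metric has volume proportional to $K^2$, but it can
collapse and its curvature can concentrate \cite{CT06}. Small models are known
in special situations: there are explicit triangulations of particular
algebraic surfaces \cite{Bur24}, and arithmetic locally symmetric manifolds are
homotopy equivalent to simplicial complexes of size linear in the volume
\cite{FHR22}. As far as we know, the only bounds that apply to all surfaces come
from real algebraic geometry. For instance, cylindrical decomposition divides a
compact algebraic subset of $\R^n$ defined by $m$ equations of degree $d$ into
at most
\[
 (2d)^{3^{n+1}}m^{2^n}
\]
regular cells, see Kweon and Venkatesh \cite[Thm.~3]{KV25}. For surfaces, this
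gives a large power of the degree.

Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $X$ be a
smooth complex projective surface and $A$ a very ample line bundle such that
$A-K$ is ample. Set $v=A^2$. Then $X$ has
\begin{itemize}
\item a smooth triangulation with at most $Cv\log(2v)$ simplices, in which each
vertex belongs to at most $C$ simplices;
\item a Riemannian metric with sectional curvature in $[-1,1]$, injectivity
radius at least $1$ and volume at most $Cv\log(2v)$.
\end{itemize}
\end{theorem}

If $K$ is ample, we can take $A=5K$ by \cite{Bom73}. On the other hand, the
number of simplices in a triangulation is at least the Euler characteristic,
which is at least $K^2/3$ by the Miyaoka--Yau inequality. Hence the bound is
close to optimal for each individual surface.

\begin{corollary}
Let $X$ be a smooth complex projective surface with $K$ ample. The least number
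of simplices in a smooth triangulation of $X$ lies between $K^2/3$ and
$CK^2\log(2K^2)$, with $C$ an absolute constant.
\end{corollary}

We also obtain a bound in terms of equations. Complete intersections show that
its exponent is optimal, since their Euler characteristic has order $d^N$.

\begin{corollary}\label{equations}
A smooth surface in $\P^N(\C)$, $N\ge3$, whose ideal sheaf is generated by forms
of degree $d$ has a smooth triangulation with at most $CN^3d^N\log(2d)$
simplices, with $C$ an absolute constant.
\end{corollary}

We do not know if the logarithm is necessary. For a minimal surface of general
type containing $(-2)$-curves, Theorem~\ref{main} applies, but we do not claim
that $A^2$ can be taken of order $K^2$.

The proof starts with a finite map $X\to\P^2$ whose degree is bounded on each
component of the preimage of a ball of fixed radius. To find it, we place $X$ in
a position analogous to the balanced embeddings of Zhang \cite{Zha96} and to the
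isotropic position of Forster \cite{For02}. Then we combine peak sections, in
the spirit of Donaldson and Auroux \cite{Don99,Aur00}. Their constants depend on
the manifold, whereas ours must not, and so we do not ask for quantitative
transversality. The projection cuts $X$ into $O(v)$ Lefschetz fibrations over
discs, each with bounded genus and boundedly many critical points.

This does not yet bound the size of a triangulation, because the pieces may be
glued in a complicated way. We show that the gluing maps and the vanishing
cycles are bounded up to powers of Dehn twists. The exponents are only bounded
by a power of $v$, and the $k$-th power of a twist has word length of order
$|k|$ in the mapping class group \cite{FLM01}. To avoid this cost we abandon the
fibration. We collect all the twists in a circle bundle over a union of
handlebodies, and rebuild this bundle by surgeries along tori. There a twist
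becomes a unipotent element of $\SL_3(\Z)$, whose $k$-th power has word length
$O(\log|k|)$ by a theorem of Lubotzky, Mozes and Raghunathan \cite{LMR93}.

The paper has three sections. The projection is constructed in
\S\ref{sec:proj} and its local monodromy is studied in \S\ref{sec:mon}. The
triangulation is assembled in \S\ref{sec:pres}.

\section{Projections with bounded local degrees}\label{sec:proj}

We keep the notation of Theorem~\ref{main}. The letters $C$ and $c$ denote
positive absolute constants, which may change from one occurrence to the next.
The word \emph{bounded} and the symbol $O$ also refer to absolute constants,
unless stated otherwise. We write $\omega$ for Fubini--Study forms and set
$dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $o=(0:0:1)$ and let
$x:\P^2\setminus\{o\}\to\P^1$ be the projection from this point. The aim of this
section is the following result.

\begin{theorem}\label{proj}
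There are an absolute constant $\delta>0$ and a finite morphism $\pi:X\to\P^2$
of degree $1024v$, whose ramification curve $R$ has the following properties.
\begin{enumerate}
\item The curve $\pi(R)$ has degree $O(v)$ and distance at least $\delta$ from
$o$, and $x\circ\pi$ is a Lefschetz pencil.
\item Let $U$ be a connected component of the preimage of a ball of radius
$\delta$. Then $\pi|_U$ has bounded degree, $U$ contains boundedly many critical
points of the pencil, and $R\cap U$ has boundedly many points in each member of
the pencil.
\item For each $\varepsilon>0$ there is $r>0$, depending only on $\varepsilon$,
such that each connected component of the part of $R$ over a disc of radius at
most $r$ in $\P^1$ has image of diameter at most $\varepsilon$ in $\P^2$.
\end{enumerate}
\end{theorem}

\subsection{A Hermitian product with bounded moments}

Set $L=4A$, $V=H^0(X,L)$ and $E=V^*$. A point $p\in X$ determines a line
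$\Lambda_p\subset E$ and a three-dimensional space $\Theta_p\supset\Lambda_p$,
the tangent space to the cone over $X$. The map
\begin{equation}\label{gauss}
 X\longrightarrow\P(E\otimes{\textstyle\bigwedge^3}E),\qquad
 p\longmapsto\Lambda_p\otimes\det\Theta_p
\end{equation}
is an embedding, with hyperplane class $G=K+4L$. A Hermitian product $H$ on $E$
induces a norm $\|\cdot\|$ on $V$, pointwise norms $|\cdot|$ on $L$ and
$\det\Theta^*$, and a K\"ahler form $\beta_H$ on $X$, namely the pullback of
$\omega$ under \eqref{gauss}.

\begin{proposition}\label{moments}
There is a Hermitian product $H$ on $E$ such that
\[
 \int_X|s|^2\beta_H^2\le C\|s\|^2\quad\text{for all }s\in V.
\]
\end{proposition}

For the proof, we have to bound the loss of degree caused by base points.

\begin{lemma}\label{drop}
Set $B=3A$ and let $W\subset H^0(X,B)$ be a nonzero subspace of codimension
$\kappa$. Let $\widehat F$ be the divisor defined by its base ideal on a smooth
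blow-up of $X$ where this ideal is invertible. Then
$B^2-(B-\widehat F)^2\le56\kappa$.
\end{lemma}

\begin{proof}
Write the base ideal as $\mathfrak a=I_Z(-F)$, with $F$ an effective divisor and
$Z$ a finite scheme. The class $M=B-F$ is nef and
\[
 B^2-(B-\widehat F)^2=F\cdot B+F\cdot M+e(Z),
\]
where $e(Z)$ is the total Samuel multiplicity. By Lech's inequality
\cite{Lec60}, $e(Z)$ is at most twice the length $\ell(Z)$.

We claim that $\mathfrak a(3B)$ has no higher cohomology. If $\dim W=1$ this
sheaf is $\cO(2B)$, and Kodaira vanishing applies. Otherwise, two general
members of the moving system cut out a finite scheme $Z'\supset Z$, and we have
the exact sequence
\[
 0\longrightarrow\cO(B+F)\longrightarrow\cO(2B)^{2}\longrightarrow
 I_{Z'}(3B-F)\longrightarrow0 .
\]
Since $H^2(B+F)=0$ by Serre duality, the last sheaf has no higher cohomology.
The claim follows, because $I_Z/I_{Z'}$ has finite support. By Riemann--Roch,
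the codimension of $H^0(\mathfrak a(3B))$ in $H^0(3B)$ equals
\[
 \tfrac12F\cdot(5B-K+M)+\ell(Z)\ \ge\ \tfrac12\big(F\cdot B+F\cdot M+e(Z)\big).
\]

Now take three sections of $A$ without common zeros. Their Koszul complex and
Kodaira vanishing show that $H^0(jA)^3\to H^0((j+1)A)$ is onto for $j\ge3$.
Hence $H^0(3B)$ is the sum of the products of $H^0(B)$ with the $28$ monomials of
degree $6$ in these sections. The codimension above is therefore at most
$28\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{moments}]
Fix a product $H_0$ with form $\beta_0$. For $H\le H_0$, write
$\beta_H=\beta_0+dd^c\Phi_H$, where $\Phi_H\le0$ is the logarithm of the ratio of
the two squared norms on $\Lambda_p\otimes\det\Theta_p$. For a large absolute
constant $C_0$, set
\[
 \cE(H)=\frac13\int_X\Phi_H(\beta_0^2+\beta_0\beta_H+\beta_H^2),\qquad
 \Psi(H)=\cE(H)-C_0\log\det(H/H_0).
\]
We use three basic properties of the energy $\cE$, see \cite{GZ17}. Its
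derivative is $\int\dot\Phi_H\beta_H^2$. It satisfies
$\cE(H)\ge\int\Phi_H\beta_H^2$. Finally, it is convex along each ray
$H_t=H_0(e^{-t\rho}\cdot,\cdot)$ with $\rho$ self-adjoint. We claim that, for
$\rho\ge0$,
\begin{equation}\label{slope}
 \limsup_{t\to\infty}\,-\cE(H_t)/t\le C\tr\rho .
\end{equation}

Write $\Phi_t$ and $\beta_t$ for the objects attached to $H_t$, and fix
$\lambda>0$. Let $V_\lambda\subset V$ be the sum of the eigenspaces of the
transpose of $\rho$ with eigenvalue at most $\lambda$, and let $\kappa(\lambda)$
be its codimension. Thus $\int_0^\infty\kappa(\lambda)d\lambda=\tr\rho$. The
functions $\Phi_t/t$ are bounded independently of $t$. By the second property of
$\cE$ and Fatou's lemma, it suffices to show that
\begin{equation}\label{level}
 \limsup_{t\to\infty}\int_{\{\Phi_t<-9\lambda t\}}\beta_t^2\le C\kappa(\lambda).
\end{equation}
Choose $a_0,\dots,a_5\in H^0(A)$ embedding $X$ in $\P^5$. Let $W$ be the space of
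those $u\in H^0(B)$ such that $a_iu\in V_\lambda$ for all $i$. It has codimension
at most $6\kappa(\lambda)$. If $W=0$, then \eqref{level} follows from
$G^2\le17^2v$ and $h^0(B)\ge\chi(3A)-\chi(A)\ge3v$.

Suppose that $W$ is nonzero and let $(u_j)$ be a basis. Since $G-4B=K+4A$ is
ample, there is a $\beta_0$-plurisubharmonic function $\psi\le0$ which differs
from $4\log\sum|u_j|^2$ by a smooth function. The Jacobian of three sections
satisfies $J(a_iu,a_ju,a_ku)=u^3J(a_i,a_j,a_k)$, and the sections
$a_lJ(a_i,a_j,a_k)$ have no common zero. Evaluating the elements of
$V_\lambda\otimes\bigwedge^3V_\lambda$ on $\Lambda_p\otimes\det\Theta_p$, we get
\[
 \Phi_t\ge\psi-4\lambda t-b
\]
with $b$ independent of $t$. Set $\psi_m=\max(\psi,-m)$ and
$\Omega=\{2\psi_m+\lambda t/2<\Phi_t\}$. For large $t$, and for $m$ large in terms
of $t$,
\[
 \{\Phi_t<-9\lambda t\}\subset\Omega\subset\{\psi<-\lambda t/4\}.
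\]
The comparison principle \cite{GZ17} gives
\begin{align*}
 \int_\Omega\beta_t^2\le\int_\Omega(2\beta_0+dd^c\Phi_t)^2
 &\le4\int_\Omega(\beta_0+dd^c\psi_m)^2\\
 &\le4G^2-4\int_{\{\psi\ge-\lambda t/4\}}(\beta_0+dd^c\psi)^2 .
\end{align*}
The last integral tends to $(G-4\widehat F)^2$ as $t\to\infty$. Since
$8B-(2G-4B)$ and $B-\widehat F$ are nef,
\[
 G^2-(G-4\widehat F)^2=4\widehat F\cdot(2G-4B)+16\widehat F\cdot(B-\widehat F)
 \le32\big(B^2-(B-\widehat F)^2\big).
\]
Lemma~\ref{drop} now implies \eqref{level}, and hence \eqref{slope}.

Take $C_0$ larger than the constant in \eqref{slope}. Then the set
$\{H\le H_0:\Psi(H)\le0\}$ is compact. Indeed, if it were not, convexity would
produce a limit ray with $\rho\ge0$ and $\tr\rho=1$ contained in this set,
contrary to \eqref{slope}. Let $H$ minimize $\Psi$ on it. For $s\in V$ and small
$\theta\ge0$, the product $H-\theta|s(\cdot)|^2$ is still at most $H_0$. At
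$\theta=0$, the derivative of $\log\det$ is $-\|s\|^2$ and that of $\Phi$ is at
most $-|s|^2$. The derivative of $\Psi$ is nonnegative, and so
$\int|s|^2\beta_H^2\le C_0\|s\|^2$.
\end{proof}

\subsection{Sections without common zeros}

We fix this product and write $\beta=\beta_H$. A \emph{frame} at $p$ is an
orthonormal basis $e=(e_0,e_1,e_2)$ of $\Theta_p$ with $e_0\in\Lambda_p$. Choose
one at each point, let $\ell_{p,0},\ell_{p,1},\ell_{p,2}\in V$ be the scalar
products with its vectors, and set $\ell_p=\ell_{p,0}$. Note that
$|\ell_p(q)|=|\ell_q(p)|$. Let $d(p,q)$ be the least distance between a frame at
$p$ and a frame at $q$, and write $\B(q,t)$ for the corresponding balls. Up to
absolute factors, $d$ is the Fubini--Study distance between the images under
\eqref{gauss}. Lelong's mean value inequality for complex submanifolds, whose
constant does not depend on the ambient dimension, gives
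\begin{equation}\label{mean}
 |s(q)|^2\le Ct^{-4}\int_{\B(q,t)}|s|^2\beta^2\qquad(s\in V,\ 0<t\le1).
\end{equation}
Taking $s=\ell_q$ here and in Proposition~\ref{moments}, we see that for
$t\le1/2$ the volume of $\B(q,t)$ lies between $ct^4$ and $C$.

Let $r_0$ be a small absolute constant and $\cN\subset X$ a maximal
$r_0$-separated set. For $q\in\cN$ and $p\in X$, set
$w(q,p)=\sup_{\B(q,r_0)}|\ell_p|$. Then
\begin{equation}\label{sums}
 \sum_{q\in\cN}w(q,p)^2\le C,\qquad\sum_{q'\in\cN}w(q,q')^2\le C .
\end{equation}
The first inequality follows from \eqref{mean} and Proposition~\ref{moments},
because the balls $\B(q,2r_0)$ have bounded overlap. It implies that
$\sum_{q'}|\ell_{q'}|^2\le C$ on $X$, and then \eqref{mean} gives the second one.

\begin{proposition}\label{sections}
There are forms $\sigma_0,\dots,\sigma_3$ of degree $8$ on $E$ and a section
$\tau$ of $K+24L$ with the following properties. Set
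$J=J(\sigma_0,\sigma_1,\sigma_2)$ and $J'=J(\sigma_0,\sigma_1,\sigma_3)$. Each of
the triples
\[
 (\sigma_0,\sigma_1,\sigma_2),\qquad(\sigma_0,\sigma_1,J),\qquad(J,J',\tau)
\]
has norm between $c$ and $C$ at every point of $X$. The maps
$\pi=(\sigma_0:\sigma_1:\sigma_2)$ and $\pi'=(J:J':\tau)$ satisfy
$\pi^*\omega\le C\beta$ and $\pi'^*\omega\le C\beta$, and $(\sigma_0:\sigma_1)$ is
a Lefschetz pencil.
\end{proposition}

\begin{proof}
For $q\in\cN$, choose the vectors $z_q=((z_{qij})_{i,j},z'_q)$ independently and
uniformly in the unit ball of $\C^{13}$. Set
\[
 \sigma_i=\sum_{q}\sum_{j=0}^2z_{qij}\,\ell_q^7\ell_{q,j},\qquad
 \tau=\sum_qz'_q\,\ell_q^{21}\,\ell_{q,0}\wedge\ell_{q,1}\wedge\ell_{q,2}.
\]
For a frame $e$, let $\xi(e)\in\C^{13}$ consist of the derivatives of the
$\sigma_i$ at $e_0$ in the directions $e_j$, and of the value of $\tau$. The three
triples are fixed polynomial functions of $\xi(e)$. Each of them vanishes on an
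algebraic subset of $\C^{13}$ of codimension $3$. Let $Z$ be the union of these
subsets. A change of frame acts on $\C^{13}$ by a unitary map preserving $Z$.

Over $\B(q,r_0)$, the term of index $q'$ contributes $O(w(q,q')^6)$ to $\xi$ and
$O(w(q,q')^5)$ to its Lipschitz constant. By \eqref{sums}, $\xi$ and all its
partial sums are bounded and have bounded Lipschitz constant. Let $t>0$ be
small, and let $\xi_q$ be the sum of the terms with $w(q,q')\ge t$. Then
$|\xi-\xi_q|\le\eta$ over $\B(q,r_0)$, where $\eta=Ct^4$.

Consider the event that $\xi_q$ comes within $2\eta$ of $Z$ somewhere over
$\B(q,r_0)$. For a frame $e$ within $r_0$ of the one chosen at $q$, the vector
$\xi_q(e)$ is an affine function of $z_q$ whose determinant has modulus at least
$1/2$. So it has bounded density, and it lies within $3\eta$ of $Z$ with
probability $O(\eta^6)$. The ball $\B(q,r_0)$ is covered by $O(\eta^{-4})$ balls
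of radius $c\eta$. Hence the event has probability $O(\eta^2)=O(t^8)$.

By \eqref{sums}, each event involves $O(t^{-2})$ of the vectors $z_{q'}$, and each
vector occurs in $O(t^{-2})$ events. Thus each event shares variables with
$O(t^{-4})$ others. For a small absolute $t$, the Lov\'asz local lemma
\cite{EL75} gives a choice which avoids all of them. Then $\xi$ is bounded and
stays at distance at least $\eta$ from $Z$, so the triples are bounded from
below. The bounds for $\pi^*\omega$ and $\pi'^*\omega$ follow from the Lipschitz
bound. Finally, a sufficiently small general perturbation of $\sigma_0$ and
$\sigma_1$ preserves these properties and gives a Lefschetz pencil.
\end{proof}

\subsection{Local degrees}

The next lemma converts integral bounds into bounds on each fiber.

\begin{lemma}\label{trace}
Let $Y$ be a reduced projective variety of pure dimension $n\le2$. Let
$s=(s_0,\dots,s_n)$ be sections of an ample Hermitian line bundle with
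$c\le|s|\le C$, and $\varphi:Y\to\P^n$ the finite map which they define. Let $m$
be a further section with $\int_Y|m|^2\varphi^*\omega^n\le C$.

Then the sum of $|m|^2$ over any fiber of $\varphi$, counted with multiplicities,
is bounded. Moreover, there is an absolute $\delta>0$ such that, if $|m(p)|=1$,
then $|m|$ is bounded from below on the component through $p$ of the preimage of
the ball of radius $\delta$ about $\varphi(p)$. In particular, this component has
bounded degree.
\end{lemma}

\begin{proof}
After a unitary change of coordinates, we work over a fixed ball about
$z_0=(1:0:\dots:0)$. There the function $g=m/s_0$ is holomorphic and $|g|$ is
comparable to $|m|$. The function $z\mapsto\sum_{\varphi(q)=z}|g(q)|^2$ is
plurisubharmonic with bounded integral. So it is bounded on a smaller ball,
which proves the first statement. It follows that the holomorphic function
\[
 F(z,t)=\prod_{\varphi(q)=z}\big(1-t\,g(q)^2\big)
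\]
is at most $e^{C|t|}$ in modulus on that ball.

Let $\varphi(p)=z_0$ and $|m(p)|=1$. Only boundedly many points of this fiber
satisfy $|g|\ge|g(p)|/8$. Hence there is $\rho\in[|g(p)|/4,|g(p)|/2]$ at distance
at least $c$ from all the values of $|g|$ on the fiber. For $|t|=\rho^{-2}$, the
factors of $F(z_0,t)$ with $|tg^2|\le1/2$ have a product of modulus at least
$e^{-C|t|}$. The remaining factors are bounded in number and bounded from below.
So $|F(z_0,t)|\ge c$. By Cauchy's estimates, $F(z,t)\ne0$ for these $t$ and for
$z$ within $\delta$ of $z_0$. Therefore $|g|>\rho$ on the component through $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{proj}]
Take $\pi$ as in Proposition~\ref{sections}. It has degree $(8L)^2=1024v$, and $R$
is the zero set of $J$. So (1) follows from the bounds on the first two triples.

Let $U$ be as in (2) and let $p\in U$ lie over the center of the ball. By
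Proposition~\ref{moments}, Lemma~\ref{trace} applies to $\pi$ and $m=\ell_p^8$.
Hence $U$ has bounded degree and $|\ell_p|\ge c$ on $U$. It follows that $U$ has
bounded volume and, by \eqref{sums}, that it meets boundedly many of the balls
$\B(q,r_0)$ with $q\in\cN$. The critical points of the pencil lie in the fiber
$J=J'=0$ of $\pi'$. Lemma~\ref{trace}, applied to $\pi'$ and to
$m=\ell_q^{21}\ell_{q,0}\wedge\ell_{q,1}\wedge\ell_{q,2}$, bounds their number in
each of these balls.

Next, let $\chi$ be a fixed cutoff function on the ball of radius $\delta$, equal
to $1$ on the concentric ball of radius $\delta/2$, and pull it back to $U$. The
curvature of the bundle containing $J$ is at most $C\beta$. By the
Poincar\'e--Lelong formula,
\[
 \int_{R\cap U}\chi\,\pi^*\omega\le
 C\int_U\beta^2+C\int_U\big|\log|J|\big|\,\pi^*\omega^2 .
\]
The right-hand side is bounded, because $\pi^*\omega^2\le C|J|^2\beta^2$ and
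$|J|\le C$. For a section $m$ of $8L$, the values of $|m|^2$ on the part of $U$
over the smaller ball are at most $C\int_U|m|^2\pi^*\omega^2$, by the mean value
argument in Lemma~\ref{trace}. Summing over all $U$ and over a bounded cover of
$\P^2$, we obtain
\[
 \int_R|\ell_p^8|^2\,\pi^*\omega\le C\qquad\text{for all }p\in X.
\]

Since $\pi(R)$ stays away from $o$, Lemma~\ref{trace} applies to $Y=R$,
$s=(\sigma_0,\sigma_1)$ and $m=\ell_p^8$. Its first statement completes the proof
of (2). Its second statement shows that the components of $R$ over a disc of
fixed radius in $\P^1$ have bounded degree. On such a component, the remaining
affine coordinate of $\P^2$ is bounded. So it is a root of a monic polynomial of
bounded degree whose coefficients are bounded holomorphic functions of $x$. The
roots of such polynomials are uniformly H\"older continuous, which gives (3).
\end{proof}

\section{Local monodromy}\label{sec:mon}

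From now on, an object is called \emph{standard} if it belongs to a finite list
that is fixed independently of $X$.

\subsection{Tubes}

We cover $\P^2\setminus\{o\}$ by its two usual affine charts, with coordinates
$(x,y)$ and $|x|\le2$. In each of them, $y$ is bounded on $\pi(R)$. For a round
disc $D$, we write $tD$ for the concentric disc dilated by $t$.

\begin{definition}
Let $\Delta$ and $D$ be closed round discs in the $x$-plane and in the $y$-plane,
with $\Delta\times D$ inside a ball of radius $\delta$. A \emph{tube over $\Delta$
with disc $D$} is a connected component of $\pi^{-1}(\Delta\times D)$ which meets
$R$, and does so only over $\Delta\times\frac12D$.
\end{definition}

A tube is a Lefschetz fibration over $\Delta$ with boundedly many critical
points, trivialized near the boundary of the fibers. The components of the
fibers form a covering of $\Delta$, and so the fibers are connected. Each smooth
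fiber is a cover of $D$ with bounded degree and boundedly many branch points.

\begin{lemma}\label{tubes}
For each small $\varepsilon>0$ there are a number $r>0$ and a finite set $\cD$ of
discs of radius at most $\varepsilon$, both depending only on $\varepsilon$, with
the following property. Over each disc $\Delta$ of radius at most $r$, the curve
$R$ is covered by pairwise disjoint tubes with discs in $\cD$.
\end{lemma}

\begin{proof}
Let $\rho_0$ be much smaller than $\varepsilon$. By Theorem~\ref{proj}(3), for
small $r$ the coordinate $y$ maps each component $Z$ of $R$ over $\Delta$ into a
disc of radius $\rho_0/2$, whose center $y_Z$ lies in a fixed finite set. Let
$T(Z,\rho)$ be the component of $\pi^{-1}(\Delta\times\{|y-y_Z|\le\rho\})$ which
contains $Z$.

We maintain a list of pairs $(Z,\rho)$, and assign each component of $R$ to a pair
in such a way that it lies in $T(Z,\rho/2)$. Start with all the pairs
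$(Z,\rho_0)$. Suppose that $T(Z,\rho)$ meets $T(Z',\rho')$ with $\rho\ge\rho'$. Then
$T(Z',\rho')\subset T(Z,3\rho)$, and we replace both pairs by $(Z,10\rho)$. A pair
with $\rho=10^j\rho_0$ has more than $j$ components assigned to it. Each of them
meets every fiber over $\Delta$, so $j$ is bounded by Theorem~\ref{proj}(2). When
the process stops, the sets $T(Z,\rho)$ are the required tubes.
\end{proof}

We will use three absolute values of $\varepsilon$, so that all discs $D$ will be
standard.

\subsection{Short words}\label{sec:short}

Let $S$ be a compact connected oriented surface with boundary, and $\Mod(S)$ its
mapping class group relative to the boundary. Fix a smooth function
$h:[0,1]\to[0,1]$ which vanishes near $0$ and satisfies $h(1-s)=1-h(s)$. An
\emph{annulus} is an orientation preserving embedding $a$ of $[0,1]\times\R/\Z$ in
the interior of $S$ whose core is not null-homotopic. We identify it with its
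composition with $(s,\theta)\mapsto(1-s,-\theta)$. The twist $t_a$ is given on the
annulus by $(s,\theta)\mapsto(s,\theta+h(s))$.

\begin{definition}
A \emph{word} is a sequence of letters of two kinds. A \emph{plain letter} is a
diffeomorphism of $S$ which is the identity near the boundary. A \emph{twist
letter} is a symbol $t_a^k$ with $k\in\Z$. A word is \emph{short} if it has
bounded length, its plain letters and its annuli are standard, and its exponents
are at most $Cv^C$ in absolute value.
\end{definition}

To read monodromies as words, we mark the fibers. For a standard disc $D$, let
$\cH$ be the space of connected covers of $D$ of bounded degree, branched over
boundedly many points of $\frac12D$, with the sheets labeled over a base point of
$\partial D$. It is a finite union of finite covers of configuration spaces. It is
a semialgebraic subset of a Hurwitz space \cite{Ful69}, and it carries a
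universal bundle of surfaces, trivialized near the boundary of the fibers. We
partition $\cH$ into finitely many open simplices by lifting a semialgebraic
triangulation of the configuration spaces, and we trivialize the bundle over each
simplex. This identifies each cover with a standard surface, and we call the
identification its \emph{marking}. Two such systems of markings differ by
finitely many mapping classes, because a semialgebraic set has finitely many
components.

A value of $x$ is \emph{special} if the corresponding line through $o$ is not
transverse to the reduced curve $\pi(R)$. There are finitely many special values,
and they include the critical values of the pencil. Outside of them, the fibers
of a tube define a continuous map to $\cH$.

\begin{proposition}\label{monodromy}
Let $T$ be a tube over $\Delta$, with its fibers marked as above.
\begin{enumerate}
\item The parallel transport along a circular arc in $\frac12\Delta$ which avoids
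the special values is represented by a short word.
\item In all fibers sufficiently close to a singular fiber over $\frac12\Delta$,
the vanishing cycle is isotopic to a standard curve.
\end{enumerate}
\end{proposition}

There is nothing to prove if the fiber $S$ is a disc. Otherwise, we extend each
fiber to a cover of $\P^1$ which, outside of $D$, is branched only over $\infty$.
This adds one disc for each boundary circle. In each added disc we mark the
point over $\infty$ and one point, chosen by means of the labels, over a fixed
point outside of $D$. We get a surface $\widehat S$ of bounded genus $g$ with a
bounded number $n$ of marked points. The group $\Mod(S)$ embeds in the mapping
class group of $\widehat S$ \cite[\S3.6]{FM12}. We also get a semialgebraic map from
the relevant component of $\cH$ to $M_{g,n}$, and a holomorphic map
\[
 \varphi:\Delta\longrightarrow\overline M_{g,n}\subset\P^N,
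\]
where the projective embedding is fixed. We control this map with the Schwarz
lemma, as is done in the finiteness theorem of \cite{IS88}.

\begin{lemma}\label{length}
The restriction of $\varphi$ to a circular arc in $\frac12\Delta$ is a path of
bounded length.
\end{lemma}

\begin{proof}
Rescale $\Delta$ to the unit disc. Let $\Sigma$ be the set of critical values and
$\lambda|dx|$ the hyperbolic metric of their complement in the open disc. On
$\frac78\Delta$ we have $c\le\lambda\le C/\operatorname{dist}(x,\Sigma\cup\partial\Delta)$,
so $\log\lambda$ has bounded $L^1$ norm there. Its Laplacian is $\lambda^2$ minus
masses $2\pi$ at the points of $\Sigma$. Integrating against a cutoff function, we
see that $\frac34\Delta$ has bounded hyperbolic area.

Holomorphic maps to Teichm\"uller space do not increase distances
\cite{Roy71}. Up to constants, the Teichm\"uller metric dominates the
Weil--Petersson metric \cite{Lin74}. The latter dominates the metric induced by
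$\P^N$, by its asymptotics in plumbing coordinates \cite{Mas76,Wol03}. Hence
$\varphi$ has bounded area on $\frac34\Delta$.

Write $\varphi=(f_0:\dots:f_N)$ in a random unitary basis. By Crofton's formula and
Fubini's theorem, for some basis each $f_i$ has boundedly many zeros in
$\frac34\Delta$ and each $\log(|f_i|/|f|)$ has bounded $L^1$ norm there. Let $p_i$ be
the monic polynomial with these zeros. Then $f_i/f_0=e^{h_i}p_i/p_0$, where
$\operatorname{Re}h_i$ is harmonic with bounded $L^1$ norm. So
$\operatorname{Re}h_i$ and $h_i'$ are bounded on $\frac12\Delta$. The speed of
$\varphi$ is therefore at most $C$ plus $C$ times that of $(p_0:\dots:p_N)$. A rational
curve of bounded degree maps circles to paths of bounded length, again by
Crofton's formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{monodromy}]
Cover $\overline M_{g,n}$ by finitely many semialgebraic open sets $\cO$, each
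contained in the image of a Kuranishi polydisc \cite{ACG11}. The monodromy group
of a family of smooth curves which maps into $\cO$ has a subgroup of finite index
made of products of twists about fixed disjoint curves. This applies to the
monodromy group $\Pi\subset\Mod(S)$ of each of the finitely many components $\cH'$
of the preimage of $\cO$ in $\cH$. The curves which occur with nonzero exponent
are disjoint from $\partial S$ up to isotopy, because $\Pi$ fixes $\partial S$. As
each added disc has only two marked points, these curves can be moved into $S$.
We refine the triangulation so that each $\cH'$ is a union of open simplices.

By Lemma~\ref{length}, an arc as in (1) is a union of boundedly many arcs, each
of which maps into one $\cH'$. Along it, the branch points are boundedly many
roots of the equation of $\pi(R)$, which has degree $O(v)$. The Milnor--Thom
bound, in a bounded number of variables, shows that the arc changes simplex at
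most $Cv^C$ times. Each change modifies the marking by a standard mapping class.
So the transport along each of the smaller arcs has the form $f\gamma f'$, where
$f$ and $f'$ are standard and $\gamma\in\Pi$ has word length at most $Cv^C$. Such
an element $\gamma$ is a standard element times a product of commuting twists
with exponents at most $Cv^C$. This proves (1).

A small loop around a critical value also maps into one $\cH'$. Hence a nonzero
power of the twist about the vanishing cycle is a product of twists about
disjoint standard curves. The vanishing cycle is therefore trivial or isotopic to
one of them, which proves (2).
\end{proof}

\subsection{Relations between short words}

We consider the following moves on words.
\begin{itemize}
\item[(M1)] Insert or delete a block of plain letters whose product is trivial in
$\Mod(S)$.
\item[(M2)] For a prescribed $k$, regard $t_a^k$ as a plain letter.
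\item[(M3)] Replace $f\,t_a^k$ by $t_{f\circ a}^k\,f$, where $f$ is plain.
\item[(M4)] Exchange two adjacent twist letters with disjoint annuli.
\item[(M5)] Replace $t_a^kt_a^l$ by $t_a^{k+l}$.
\end{itemize}
A \emph{scheme} is a finite sequence of moves in which all plain letters and annuli
are specified, while the exponents are left free except in (M2). The next result
rests on the freeness of large powers of twists \cite{Kob12}. We prove the form
that we need with subsurface projections, following \cite{CLM12}.

\begin{proposition}\label{relations}
A short word which is trivial in $\Mod(S)$ is reduced to the empty word by a
standard scheme.
\end{proposition}

Call a product $t_{a_1}^{k_1}\cdots t_{a_m}^{k_m}$ \emph{reduced} if, between any two
letters with isotopic cores, there is a letter whose core meets them essentially.

\begin{lemma}\label{free}
Let $u=t_{a_1}^{k_1}\cdots t_{a_m}^{k_m}$ be reduced, with $m\ge1$ and fixed annuli. If
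all the $|k_i|$ tend to infinity, then $u$ leaves every finite subset of $\Mod(S)$.
\end{lemma}

\begin{proof}
Close $S$ by attaching one-holed tori, let $c_i$ be the core of $a_i$, and fix a
filling system of curves $\mu$. Let $d_c$ denote the distance between projections
to the annular complex of a curve $c$ \cite{MM00}. In this proof, bounded means
bounded independently of the exponents. The power $t_{a_1}^k$ moves projections to
$c_1$ by $|k|$, up to a bounded error. A power of a twist about a curve which is
disjoint from $c_1$ and not isotopic to it moves them by a bounded amount, since
it fixes a curve crossing $c_1$.

We show by induction on $m$ that $d_{c_1}(\mu,u\mu)\to\infty$. Write
$u=t_{a_1}^{k_1}u'u''$, where $u''$ starts with the first letter whose core $c_l$
meets $c_1$ essentially, and is empty if there is no such letter. Since $u$ is
reduced, $u'$ moves projections to $c_1$ by a bounded amount. If $u''$ is not
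empty, then $d_{c_l}(c_1,u''\mu)\to\infty$ by induction. Behrstock's inequality
\cite{Beh06} says that $d_{c_l}(c_1,u''\mu)$ and $d_{c_1}(c_l,u''\mu)$ cannot both be
large. In both cases $d_{c_1}(\mu,u'u''\mu)$ is bounded, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{relations}]
We can fix everything in the word except the exponents. The exponent vectors to
which a given scheme applies are the solutions of a system of integer linear
equations, so there are countably many such sets. If no finite number of them
covered the trivial words, there would be a sequence of trivial words which
eventually leaves each of them. Hence it suffices to show that every sequence of
trivial words has a subsequence which is reduced by a single scheme.

We use induction on the number of twist letters. On a subsequence, each exponent
is constant or tends to infinity in absolute value. Apply (M2) to the constant
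ones, and move all plain letters to the right with (M3). If no twist letter
remains, we finish with (M1). Otherwise, the product of the twist letters is a
fixed mapping class, and so it is not reduced by Lemma~\ref{free}. The moves (M1)
and (M3) allow us to replace an annulus by any isotopic one. Thus we can bring two
letters with the same annulus together by (M4), and merge them by (M5).
\end{proof}

\section{Small presentations and triangulations}\label{sec:pres}

\subsection{Preliminaries on presentations}\label{sec:prelim}

\begin{definition}
A \emph{presentation of size $n$} of a compact manifold is an atlas with at most $n$
charts such that each chart meets boundedly many others, the targets of the charts
and the transition maps are standard, and standard compact subsets of the targets
still cover the manifold. The targets can be arbitrary manifolds. A further
structure, such as a submanifold, a triangulation or a bundle with local
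trivializations, is \emph{locally standard} if it is standard in each chart.
\end{definition}

The charts of a presentation can be colored with boundedly many colors, so that
charts of the same color are far apart. A construction which proceeds chart by
chart can then be performed one color at a time. At each stage only finitely many
local problems occur, and we fix a solution of each of them once and for all. The
outcome is therefore locally standard. We use this principle without further
comment for partitions of unity, collars, tubular neighborhoods, general position
and the rounding of corners.

In particular, a closed manifold with a presentation of size $n$ has a locally
standard Riemannian metric, with bounded curvature, injectivity radius at least $c$
and volume $O(n)$. Whitehead's construction \cite[\S10]{Mun66} gives a locally
standard smooth triangulation, with $O(n)$ simplices and bounded valence.
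Conversely, in dimension at most three a triangulation of bounded valence is
smoothed by the same principle, relative to the boundary, because the local
smoothing problems have no obstruction.

By a circle bundle we mean one with structure group $O(2)$ and oriented total
space. Given a section over the boundary of an embedded cooriented disc in a
three-dimensional base, the relative Euler number over the disc is a well-defined
integer. It changes sign with the coorientation.

\subsection{Removing a circle bundle}

\begin{proposition}\label{necks}
The manifold $X$ is the union of two compact manifolds $X_0$ and $P$, glued along
their boundaries, where $P\to Q$ is a circle bundle over a disjoint union of
handlebodies, not necessarily orientable. Moreover:
\begin{enumerate}
\item $X_0$ and $Q$ have presentations of size $O(v)$, in which the bundle
$\partial X_0\to\partial Q$ is locally standard;
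\item $Q$ is a locally standard regular neighborhood of a graph $\Gamma$ of valence
at most $3$;
\item the Euler numbers of $P$ over the discs dual to the edges of $\Gamma$,
relative to locally standard sections, are at most $Cv^C$ in absolute value.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Cells and tubes.} Remove from $X$ the preimage of the ball of radius
$\delta/2$ about $o$. It consists of $O(v)$ copies of this ball, which we will put
back at the end as standard charts. What remains is a Lefschetz fibration over
$\P^1$.

Fix a small $\varepsilon_2$ and a triangulation of $\P^1$ by geodesic triangles, each
contained in $\frac12\Delta$ for a disc $\Delta$ to which Lemma~\ref{tubes} applies
with $\varepsilon_2$. The restrictions of the resulting tubes to the triangles are
the \emph{face tubes}. Take $\varepsilon_1$ much smaller than the radii of their
discs, subdivide the edges, and define \emph{edge tubes} in the same way. Finally,
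define \emph{vertex tubes} over all the vertices, with a still smaller
$\varepsilon_0$. There are $O(v)$ tubes, because there are boundedly many cells and
discs and $\pi$ has degree $O(v)$. After composing $\pi$ with a general rotation
fixing $o$, we can assume that the edges avoid the special values, and that no
geodesic from a vertex contains two special values of the same triangle.

A fiber of a tube is connected and meets $R$. By the choice of the radii, a tube
over a cell is therefore contained in a tube over each incident cell of higher
dimension. By the maximum principle for $y$, each component of the complement of
the smaller fiber in the larger one meets the boundary of the latter. So a curve
which is not null-homotopic in the smaller fiber is not null-homotopic in the
larger one.

Choose a fixed smooth map $\P^1\to\P^1$ which collapses a disc about each vertex to
that vertex and a band along each edge to that edge. We take it to be a
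diffeomorphism from the rest onto the open triangles, and to be joined to the
identity by a homotopy through diffeomorphisms. Pulling back the fibration by this
map does not change its total space up to diffeomorphism, since no critical value
lies on an edge. Thus we can assume that the branched cover is constant over the
vertex discs and constant across the bands.

Outside of the vertex tubes over the discs, the edge tubes over the bands and the
face tubes over the remaining regions, the cover is uniformly unramified. There
we use as charts the lifts of the members of a fixed finite family of small open
sets. There are $O(v)$ of them. It remains to choose models for the tubes.

\emph{Vertices.} We identify each vertex tube, by its marking, with the product of
a standard surface and a disc. The fiber of an edge tube or of a face tube over a
vertex is a union of vertex tubes and of boundedly many unramified standard
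pieces. So it is now identified with a standard surface. This identification
differs from its marking by a standard mapping class. Indeed, both are determined
by the points of $\cH$ which describe the vertex tubes, and their difference is
constant on the pieces of a finite semialgebraic partition of these data.

\emph{Edges.} A word defines a bundle over an interval: take products over
consecutive subintervals and glue them by the letters. By
Proposition~\ref{monodromy}(1), each edge tube is isomorphic to the bundle of a
short word, compatibly with the identifications already made at its ends and near
the boundary of its fibers. We extend this model constantly across the band.

\emph{Faces.} Let $T$ be a face tube with fiber $S$. The models above describe its
restriction to the boundary circle by a short word $u$. Letters which come from
different edge tubes over the same edge have disjoint supports, and we order them
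arbitrarily. Join a vertex to the critical values of $T$ by geodesics. By
Proposition~\ref{monodromy},
\begin{equation}\label{factor}
 u=\prod_ju_jf_ju_j^{-1}\quad\text{in }\Mod(S),
\end{equation}
where there are boundedly many factors, the $u_j$ are short words, and $f_j$ is the
twist about a standard vanishing cycle, regarded as a plain letter. By
Proposition~\ref{relations}, this relation is reduced by a standard scheme.

Draw the scheme as a graph in a disc, with an edge for each letter and a vertex
for each move. Take the product with $S$ over each complementary region, and glue
across each edge by its letter. Around a vertex of type (M2), (M3), (M4) or (M5),
the gluing maps compose exactly to the identity. Over a small disc about a vertex
of type (M1), we fill in by means of a fixed isotopy. Then we glue the boundary
arcs labeled $u_j$ and $u_j^{-1}$ to each other, and fill each hole labeled $f_j$
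with a standard fibration having one critical point.

The result is a Lefschetz fibration with the same boundary and the same vanishing
cycles as $T$. Hence the two are isomorphic \cite{Kas80}. They are diffeomorphic
relative to the boundary, because the components of the group of diffeomorphisms
of a surface relative to its nonempty boundary are contractible \cite{ES70}. This
is used both for $S$ and for the base disc. We take this fibration as the model
of $T$.

\emph{The circle bundle.} The edges labeled by twist letters continue across the
bands from one face tube to another. They form an abstract graph $\Gamma$, with
trivalent vertices at the moves (M5) and ends at the moves (M2). At the moves (M3)
and (M4) they simply continue. We add bivalent vertices where they cross the bands.
Let $P$ be the union of the products of the annuli of these letters with thin
neighborhoods of the corresponding edges and vertices. At a move (M4) the two
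annuli are disjoint. All the gluing maps inside $P$ preserve the circles
$\{s\}\times\R/\Z$ and act on them by isometries. So $P$ is a circle bundle over a
regular neighborhood $Q$ of $\Gamma$.

The variable exponents only affect gluing maps in the interior of $P$, and they do
not affect the induced maps on $Q$. Therefore the closure $X_0$ of the complement of
$P$, the base $Q$ and the bundle over $\partial Q$ are described by standard data in
each tube. Each tube has bounded degree, and so it meets boundedly many other
charts. This gives (1) and (2). For an edge labeled $t_a^k$, the Euler number in
(3) is $\pm k$. Each such $k$ is a sum of boundedly many exponents from
\eqref{factor}, which gives (3).
\end{proof}

\subsection{Circle bundles over handlebodies}

We now change the presentation of the circle bundle in its interior.

\begin{proposition}\label{filling}
Let $Q$ be a handlebody with a presentation of size $n$, which is a locally standard
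regular neighborhood of a connected graph $\Gamma$ of valence at most $3$. Let
$P\to Q$ be a circle bundle which is locally standard over $\partial Q$. Suppose that
its Euler numbers over the discs dual to the edges, relative to locally standard
sections, are at most $M\ge2n$ in absolute value. Then $P$ has a presentation of size
$O(n\log M)$ which extends the given one on $\partial P$.
\end{proposition}

We first treat the case of a ball. The coarsening used in the next proof is that of
Kirkpatrick \cite{Kir83}.

\begin{lemma}\label{sphere}
A triangulated $2$-sphere with $n$ triangles and bounded valence is the boundary of
a triangulated ball with $O(n)$ tetrahedra and bounded valence.
\end{lemma}

\begin{proof}
We use two operations. First, at least half of the vertices have valence at most
$11$, so there is an independent set of such vertices containing at least $1/24$ of
all the vertices. We can delete them and triangulate the holes. This multiplies the
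maximal valence by a bounded factor. Second, we can pass to the dual cell
decomposition, triangulate each polygon by a zigzag, and subdivide barycentrically.
This multiplies the size by at most an absolute constant $C_1$ and gives valence at
most $C_1$, whatever the previous valence was.

Apply the first operation a fixed large number of times, and then the second one.
If $n$ is large, this halves the size and returns to valence at most $C_1$. Every
step consists of local changes of bounded size. So the whole round is realized by a
triangulation of $S^2\times[0,1]$ with bounded valence and $O(n)$ tetrahedra. We
repeat until the size is bounded and finish with a cone. The sizes form a geometric
series.
\end{proof}

\begin{lemma}\label{ball}
Let $S^2$ have a presentation of size $n$. A locally standard circle bundle over it
with Euler number zero extends to a locally standard bundle over a ball with a
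presentation of size $O(n)$.
\end{lemma}

\begin{proof}
Choose a locally standard section with isolated singularities of index $\pm1$. There
is a locally standard simple closed curve through all of them, obtained by going
around a spanning tree of a triangulation. Make it a subcomplex and attach an
abstract polygon along it. The indices add up to zero, so we can match positive and
negative points by disjoint chords of the polygon. Triangulate the remaining regions
by zigzags, subdividing as needed. We get two spheres of size $O(n)$ and bounded
valence which share the polygon, and we fill them using Lemma~\ref{sphere}. In the
resulting ball, the chords are disjoint locally standard arcs. The bundle which is
trivialized outside of these arcs and has index $\pm1$ around each of them is the
required extension.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{filling}]
Choose a spanning tree of $\Gamma$. For each edge $e$ outside of it, let $D_e$ be the
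dual disc and $k_e$ its Euler number. Cutting $Q$ along these discs gives a ball.
Extend the boundary bundle over each $D_e$ with Euler number zero. The resulting
bundle over the boundary of the ball has Euler number zero, because this is so for
$P$ and the changes on the two copies of $D_e$ cancel. By Lemma~\ref{ball}, we get a
new presentation of $Q$ of size $O(n)$ and a locally standard bundle $P_0$ which
extends $\partial P$.

An extension of the boundary bundle is determined, relative to the boundary, by its
Euler numbers over the $D_e$, because every map from $S^2$ to the circle is
null-homotopic. Let $z$ be the integer cycle in $\Gamma$ with coefficient $k_e$ on each
edge outside of the tree. Its coefficients are $O(M^2)$. Then $P$ is obtained from
$P_0$ by twisting along $z$. Here, twisting $k$ times along an oriented knot in $Q$ means
changing the bundle over a tubular neighborhood, so that the Euler number over a
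transverse disc increases by $k$.

We claim that
\begin{equation}\label{walks}
 z=\sum_{j=1}^mk_j\gamma_j,\qquad m=O\big(\min(n,\log M)\big),\qquad|k_j|=O(M^2),
\end{equation}
where each $\gamma_j$ is a closed walk which passes through each edge at most three
times. If $n\le\log M$, we use the fundamental cycles of the tree. Otherwise, observe
that the edges where $z$ is odd form disjoint circuits. Orient them, subtract them from
$z$ and divide by two. After $O(\log M)$ steps all coefficients are $0$ or $\pm1$, and so
$z=\sum2^jz_j$ with each $z_j$ a sum of disjoint circuits. Adding to $z_j$ every edge
once in each direction gives a connected balanced directed graph. An Euler circuit of
it is the required walk.

For each term $k\gamma$ of \eqref{walks}, we attach a collar $\partial Q\times[0,1]$ of
size $O(n)$ and do the twisting there. Write $k=2k'+k''$ with $k''\in\{0,1\}$. The
walk $\gamma$ and its double are represented by disjoint locally standard knots in the
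collar. Twisting $k''$ times along the first one is a locally standard operation.

The second knot preserves the orientation of $Q$, and hence that of the fibers. So the
bundle over its neighborhood has a locally standard trivialization
$S^1\times D^2\times S^1$, where the first circle has size $O(n)$. Twisting $k'$ times
amounts to regluing this piece by
\[
 (\theta_1,\theta_2,\theta_3)\longmapsto(\theta_1,\theta_2,\theta_3\pm k'\theta_2).
\]
To the boundary of its complement we first attach the product of $S^1\times S^1$ with an
annulus of size $O(n)$, which shortens the first circle to bounded size by repeated
halving. We now have to glue two standard $3$-tori by an elementary matrix of
$\SL_3(\Z)$ with entry $\pm k'$. By \cite{LMR93}, this matrix is a product of
$O(\log M)$ elements of a fixed finite generating set. We insert one standard copy of
$T^3\times[0,1]$ for each factor, and close up with a standard $T^2\times D^2$.

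Each term of \eqref{walks} thus costs $O(n+\log M)$. The total size is
$O(\min(n,\log M)(n+\log M))=O(n\log M)$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $X=X_0\cup P$ as in Proposition~\ref{necks}. The sizes of the components of $Q$ add
up to $O(v)$. We apply Proposition~\ref{filling} to each of them with $M=Cv^C$, and glue
the results to $X_0$ along collars. This gives a presentation of $X$ of size
$O(v\log(2v))$. By \S\ref{sec:prelim}, it yields the triangulation and, after a bounded
rescaling, the metric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{equations}]
Let $H$ be the hyperplane class. The conormal bundle twisted by $dH$ is globally
generated, and so its determinant $(N-2)dH-K-(N+1)H$ is nef. Hence Theorem~\ref{main}
applies with $A=(N-2)dH$. By B\'ezout's inequality, $H^2\le d^{N-2}$ and therefore
$v\le N^2d^N$.
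\end{proof}

\end{document}
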